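\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\title[Homoclinic orbits from barcodes]{Homoclinic orbits from barcodes and generic positivity of entropy for Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\ge 2$, a $C^\infty$-open and dense set of contact forms on the standard sphere $S^{2n-1}$ have a transverse homoclinic orbit. Their topological entropy and $\SH$-barcode entropy are therefore positive. We prove the same for Hamiltonian diffeomorphisms of $\C P^n$ and of other monotone manifolds with semisimple quantum homology. The main tool is a $C^\infty$ connecting lemma in all dimensions, obtained by following a single bar along a monotone deformation.
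\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\emph{Barcode entropy} records how fast the number of bars of a definite length grows in a Floer-theoretic barcode. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} defined it for Hamiltonian diffeomorphisms. Fender, Lee and Sohn \cite{FLS} defined the $\SH$-barcode entropy $\hbar^{\SH}$ of the Reeb flow on the boundary of a Liouville domain, and showed that it never exceeds the topological entropy $h_{top}$. It was then bounded from below by the entropy of any hyperbolic set \cite{CGGM}. See \cite{Survey} for a survey.

These inequalities do not decide whether either number is positive. On some contact manifolds every Reeb flow has positive entropy, because a Floer homology grows exponentially \cite{MS,AM}. The standard sphere lies at the other extreme: the symplectic homology of its filling vanishes, and it carries integrable Reeb flows. There one expects positive entropy for a \emph{typical} contact form. The expected mechanism is the one found by Poincar\'e, a transverse homoclinic orbit.

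Whether a typical conservative system has such orbits is an old problem. In the $C^1$-topology it was settled by Takens \cite{Takens}; see also \cite{Xia}. Contreras \cite{Contreras} proved the corresponding statement for geodesic flows in the $C^2$-topology on metrics. In the $C^\infty$-topology, the answer is positive for area-preserving maps of surfaces, by Pixton \cite{Pixton}, Oliveira \cite{Oliveira} and Le Calvez--Sambarino \cite{LS}. It is also positive for Reeb flows in dimension three, by Colin, Dehornoy, Hryniewicz and Rechtman \cite{CDHR}. These proofs rely on the topology of surfaces.

In higher dimensions, horseshoes appear near a generic closed orbit with an elliptic multiplier \cite{Zehnder,Contreras}. However, such an orbit is not known to exist, even on a convex hypersurface. For a hyperbolic orbit, the closest results we know are those of \cite{GG,CGGM2}. They show that such an orbit forces infinitely many closed orbits, on $\C P^n$ and, under index conditions, on the sphere. They give neither homoclinic orbits nor entropy.

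In this paper, we use barcodes to produce homoclinic orbits in every dimension. We prove the following:
\begin{itemize}
\item When the bars of a Floer barcode have bounded length, hyperbolic orbits acquire homoclinic orbits under explicit $C^\infty$-small perturbations.
\item On $S^{2n-1}$ and on $\C P^n$, both entropies are positive on a $C^\infty$-open and dense set.
\end{itemize}

\subsection{Results}
Spaces of contact forms and of diffeomorphisms carry the $C^\infty$-topology, and the contact structure is fixed. A property is \emph{generic} if it holds on a residual set. Contact forms on the standard sphere correspond to star-shaped hypersurfaces in $\R^{2n}$.

\begin{thm}\label{thm sphere}
Let $n\ge 2$. The contact forms on the standard sphere $S^{2n-1}$ whose Reeb flow has a transverse homoclinic orbit form an open and dense set. For each of them
\[0<\hbar^{\SH}\le h_{top},\]
and the number of closed Reeb orbits grows exponentially with the period.
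\end{thm}

Positively curved convex hypersurfaces form an open set, so the theorem also holds among them. To our knowledge it is new for every $n\ge 3$, including the convex case. For comparison, Viterbo \cite{Viterbo} proved that a generic star-shaped hypersurface has infinitely many closed characteristics when $n$ is even.

The next theorem concerns individual orbits. For a Liouville domain $W$ with $\SH(W)=0$, let $c(\alpha)<\infty$ be the symplectic homology capacity of a contact form $\alpha$ on $\partial W$; see Theorem \ref{thm bounded bars}. We write $\mu$ for the Conley--Zehnder index.

\begin{thm}\label{thm Reeb generic}
Let $W$ be a Liouville domain with $\SH(W;\Z_2)=0$. A generic contact form $\alpha$ on $\partial W$ has the following properties.
\begin{enumerate}
\item Every simple hyperbolic closed orbit of period greater than $c(\alpha)$ has a transverse homoclinic orbit.
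\item If $W\subset\R^{2n}$ is star-shaped, so does every simple hyperbolic closed orbit with $|\mu|\ge 3$. On a convex hypersurface this covers all hyperbolic closed orbits.
\item Either there is a transverse homoclinic orbit, or there are only finitely many simple closed orbits and all of them are hyperbolic.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm Ham generic}
Let $(M^{2n},\omega)$ be a closed, simply connected, monotone symplectic manifold whose even quantum homology over a field $\K$ is semisimple.
\begin{enumerate}
\item For a generic $\phi\in\Ham(M,\omega)$, all but at most $\dim H_*(M;\K)$ of the hyperbolic periodic orbits have transverse homoclinic points. For $M=\C P^n$ there are no exceptions.
\item Suppose that the minimal Chern number is at least $2$, or that $n$ is odd. Then an open and dense set of $\phi\in\Ham(M,\omega)$ have a transverse homoclinic point, and hence positive topological and barcode entropy.
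\end{enumerate}
\end{thm}

Both parts apply, for instance, to projective spaces, complex Grassmannians, quadrics and $(S^2)^n$.

These theorems rest on a connecting lemma, in which the perturbation is prescribed in advance. We state it here for the sphere.

\begin{thm}[= Theorem \ref{thm connecting Reeb}(ii)]\label{thm intro connecting}
Let $x$ be a simple hyperbolic closed Reeb orbit of a contact form $\alpha$ on the standard sphere, with $|\mu(x)|\ge3$. Let $F\ge0$ be a smooth function which vanishes near $x$, and whose zero set contains no other complete orbit. Then, for almost every $s\ge0$, the Reeb flow of $e^{sF}\alpha$ has an orbit homoclinic to $x$.
\end{thm}

The key ingredient is the bar which has a high iterate $x^k$ as an endpoint. Its length is bounded independently of $k$. As $s$ increases, the endpoint $x^k$ stays in place, and we show that the other endpoint moves monotonically. Its speed is essentially $\int_y F$ for a closed orbit $y$ of period comparable to $k$. Since it cannot move far, $\int_yF$ is usually bounded. So $y$ spends a bounded time away from $x$, and it converges to a homoclinic orbit as $k\to\infty$.

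Several ideas here have earlier sources. Deforming by a nonnegative function and reading off the motion of action values is the method of Irie's closing lemma and equidistribution theorem \cite{Irie15,Irie21}. The almost-everywhere argument is a form of Struwe's monotonicity trick \cite{Struwe}. Homoclinic orbits were obtained as limits of long periodic orbits in \cite{Rabinowitz}. The bound on bar lengths was applied to iterates of a hyperbolic orbit in \cite{CGGM2}.

To remove the second alternative of Theorem \ref{thm Reeb generic}(3) on the sphere, we use equivariant Morse theory modulo an odd prime. The model is Hingston's work on hyperbolic closed geodesics \cite{Hingston}.

\subsection{Further directions}
Our method needs a bound on the bars, so it does not treat all closed symplectic manifolds. The torus $T^{2n}$ is the first case to consider. We also do not know whether the second alternative of Theorem \ref{thm Reeb generic}(3) can occur for other domains with vanishing symplectic homology. Finally, we obtain the existence of homoclinic orbits, but not their density in the stable and unstable manifolds.

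\section{Preliminary: Barcodes and local perturbations}

\subsection{Filtered complexes}
A \emph{filtered complex} is a chain complex over a field, together with a basis of \emph{generators} and a real \emph{action} $\cA$ on that basis. The action of a chain is the largest action of a generator occurring in it, and $\cA(0)=-\infty$. We require that $\partial$ strictly lower the action of nonzero chains. Our complexes are either finite dimensional, or $\Z$-graded and finite dimensional in each degree. In the graded case all chains are homogeneous. The barcode is that of the homologies of the subcomplexes $\{\cA<t\}$.

\begin{definition}
Let $x$ be a generator. An {\bf $\boldsymbol{x}$-chain} is a chain $x+w$ with $\cA(w)<\cA(x)$. We set
\begin{align*}
e(x)&:=\min\{\cA(\partial z)\mid z\text{ is an $x$-chain}\}\in[-\infty,\cA(x)),\\
d(x)&:=\inf\{\cA(z)\mid \partial z\text{ is an $x$-chain}\}\in(\cA(x),\infty].
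\end{align*}
\end{definition}

\begin{lem}\label{lem algebra}
\mbox{}
\begin{enumerate}
\item Suppose that $x$ is the only generator of action $a$. Then exactly one bar, the {\bf bar of $\boldsymbol x$}, has the endpoint $a$. Its other endpoint is $e(x)$ if $e(x)>-\infty$, and $d(x)$ otherwise. If this endpoint is finite, it is the action of a generator, whose degree is $\deg x\pm1$ in the graded case.
\item Let $\Phi:C'\to C$ be a chain map which does not increase the action. Let $x'$ and $x$ be generators of $C'$ and $C$ with equal actions, and suppose that $\pm\Phi(x')$ is an $x$-chain. Then $e(x)\le e(x')$ and $d(x)\le d(x')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \cite{UZ}, the complex has an orthogonal basis $\{u_i,y_j,z_j\}$ with $\partial u_i=0$ and $\partial z_j=y_j$. The bars are $(\cA(u_i),\infty)$ and $(\cA(y_j),\cA(z_j)]$. Exactly one basis vector has action $a$, and after scaling it is an $x$-chain. If it is $z_j$, orthogonality gives $e(x)=\cA(y_j)$. If it is $y_j$, then $e(x)=-\infty$ and $d(x)=\cA(z_j)$. If it is $u_i$, then $e(x)=-\infty$ and $d(x)=\infty$.

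(2) Up to sign, $\Phi$ takes $x'$-chains to $x$-chains.
\end{proof}

\subsection{Floer complexes}
We work in two settings.
\begin{enumerate}
\item[(R)] $M=\widehat W$ is the completion of a Liouville domain $(W,\lambda)$, with radial coordinate $r$, and $\alpha=\lambda|_{\partial W}$. Outside a compact set, Hamiltonians have the form $\sigma r+\mathrm{const}$, where $\sigma$ is not a period of $\alpha$. Generators are the $1$-periodic orbits in all free homotopy classes. The field is $\Z_2$.
\item[(H)] $M$ is as in Theorem \ref{thm Ham generic}, with minimal Chern number $N$. Generators are capped $1$-periodic orbits. The field is $\K$. The complex is graded by $\mu$, and its homology in degree $i$ is $\bigoplus_jH_{i+n+2Nj}(M;\K)$.
\end{enumerate}
In (R), the action is $\cA_G(y)=\int_y\lambda-\int_0^1G(t,y(t))dt$. In (H), the first term is replaced by the area of the capping.

For a non-degenerate $G$, the Floer complex $\CF(G)$ is a filtered complex. Its barcode does not depend on the almost complex structure. It moves by at most $\sup|G-G'|$ when $G$ is replaced by $G'$.

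If $G'\le G$, an increasing homotopy $G_\tau$ defines a continuation map $\CF(G')\to\CF(G)$. A solution $u$ which contributes to the coefficient of $y$ in the image of $y'$ satisfies
\begin{equation}\label{eqn energy}
E(u)+\iint\partial_\tau G_\tau(t,u)\,dt\,d\tau=\cA_{G'}(y')-\cA_G(y).
\end{equation}
Both terms on the left are nonnegative.

A contact form $f\alpha$ with $f>0$ is the boundary form of the domain $\{r\le f\}\subset\widehat W$. We write $\SH^{<t}(f\alpha)$ for the filtered symplectic homology of this domain. The following known facts are our only global input from Floer theory.

\begin{thm}\label{thm bounded bars}
\mbox{}
\begin{enumerate}
\item {\rm(\cite{GS,BK})} Suppose that $\SH(W)=0$. Let $c(\alpha)$ be the infimum of the $t>0$ for which the unit vanishes in $\SH^{<t}(\alpha)$. Then $\SH^{<t}(\alpha)\to\SH^{<t+C}(\alpha)$ is zero for all $t$ and all $C>c(\alpha)$. The function $c$ is monotone and homogeneous of degree one, hence continuous.
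\item {\rm(\cite[Theorem B]{Shelukhin})} In {\rm(H)}, there is a constant $C(M,\omega)$ which bounds the length of every finite bar of every Hamiltonian.
\item {\rm(\cite{EP})} Let $M=\C P^n$, and let $A$ be the area of a line. For $i\equiv n\bmod 2$, there is exactly one infinite bar in degree $i$, and there are no other infinite bars. Its endpoint $c_i(G)$ is non-increasing in $G$ and satisfies $c_i(G)-A\le c_{i-2}(G)\le c_i(G)$.
\end{enumerate}
\end{thm}

The map in (1) is multiplication by the image of the unit in $\SH^{<C}$. The inequalities in (3) come from multiplication by the hyperplane class and from $c_{i-2n-2}=c_i-A$.

\subsection{Local perturbations}\label{subsection local}
By a \emph{system} we mean the Reeb flow on $Y=\partial W$ in (R), and the flow of $\partial_t+X_H$ on $Y=S^1\times M$ in (H). A closed orbit is \emph{hyperbolic} if its linearized return map has no eigenvalue on the unit circle. In that case
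\begin{equation}\label{eqn homogeneous}
\mu(x^j)=j\mu(x)
\end{equation}
whenever the index is defined.

An orbit $z\ne x$ in $W^s(x)\cap W^u(x)$ is \emph{homoclinic} to $x$. It is \emph{transverse} if these two manifolds meet transversally along it. Having a transverse homoclinic orbit is an open condition. By the Smale--Birkhoff theorem \cite{KH}, such an orbit yields a compact hyperbolic set with positive entropy and exponentially many closed orbits.

Let $D$ be a small disc transverse to the flow, with Darboux coordinates. Let $\psi$ be a diffeomorphism of $D$ generated by a small, compactly supported Hamiltonian $K_t$. Then $\psi$ can be \emph{inserted} into the holonomy across a flow box over $D$, by a small change of the system supported in that box.

In (H) this is clear. In (R), write $\alpha=dt+\lambda_D$ in the box, and reparametrize $K_t$ so that it vanishes near the two ends. The Reeb field of $\alpha-K\,dt$ is a positive multiple of $\partial_t+X_K$. Gray's theorem restores the contact structure by a diffeomorphism supported in the box. The construction loses only finitely many derivatives.

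\begin{lem}\label{lem transverse}
If a hyperbolic closed orbit $x$ has a homoclinic orbit, then it has a transverse one after an arbitrarily small perturbation supported away from $x$.
\end{lem}
\begin{proof}
Choose a small disc $D$ which misses $x$ and meets the homoclinic orbit in a single point $q$. The germs at $q$ of the two invariant manifolds meet $D$ in Lagrangian submanifolds. Insert a map which fixes $q$, and whose derivative at $q$ is close to the identity and makes the two tangent spaces transverse.
\end{proof}

We call a system \emph{bumpy} if all its closed orbits are non-degenerate and the linearized return map of each simple closed orbit has simple spectrum. This is a generic property. Indeed, non-degeneracy is generic \cite{Robinson,ABW}, and the finitely many orbits below a given period can be adjusted by insertions.

\section{Bars with a stationary endpoint}

\subsection{Setting and notations}\label{subsection setting}
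Let $I$ be a compact interval. Let $\{G_s\}_{s\in I}$ be a smooth family of Hamiltonians with
\[\partial_sG_s\le0.\]
In (R) we assume that $G_s$ is independent of $s$ outside a compact set. We also assume that $G_s$ is non-degenerate for almost every $s$. The next lemma shows that this costs nothing.

\begin{lem}\label{lem K}
For finitely many smooth families $G_s$, there are arbitrarily small, compactly supported Hamiltonians $K$, independent of $s$, such that each $G_s+K$ is non-degenerate for almost every $s$.
\end{lem}
\begin{proof}
All $1$-periodic orbits lie in a compact set. Choose a finite dimensional space of Hamiltonians $K$ such that $K\mapsto\phi^1_{G_s+K}(z)$ is a submersion at $K=0$, for all $s$ and all $z$ in this set. By Sard's theorem, the graph of $\phi^1_{G_s+K}$ is transverse to the diagonal for almost every pair $(K,s)$ with $K$ small. Now apply Fubini's theorem.
\end{proof}

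We fix a set $\cS$ of generators, called {\bf stationary}. We require that they be non-degenerate, that their actions be pairwise distinct, and that $G_s$ be independent of $s$ near each of them in $S^1\times M$. All other generators are called {\bf moving}. The {\bf speed} of a generator $y$ of $G_s$ is
\[v(y):=-\int_0^1\partial_sG_s(t,y(t))\,dt\ge0.\]

Near a non-degenerate parameter, there are finitely many generators with action in a bounded window. They depend smoothly on $s$. Since they are critical points of the action,
\begin{equation}\label{eqn speed}
\frac{d}{ds}\cA_{G_s}(y_s)=v(y_s).
\end{equation}
For $x\in\cS$, we write $e_s(x)$ and $d_s(x)$ for the invariants of $x$ in $\CF(G_s)$.

\subsection{The motion of the other endpoint}
As $s$ varies, the action of $x$ may be crossed by many other generators. At each crossing, the bar of $x$ may exchange its other endpoint with another bar. The following lemma says that such exchanges go in only one direction.

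\begin{lem}\label{lem monotone}
For $x\in\cS$, the functions $e_s(x)$ and $d_s(x)$ are non-decreasing on the set of non-degenerate parameters.
\end{lem}
\begin{proof}
Let $s<s'$. The linear homotopy gives a continuation map $\Phi:\CF(G_{s'})\to\CF(G_s)$, which does not increase the action. Let $u$ be a solution contributing to the coefficient of $y$ in $\Phi(x)$, where $\cA(y)\ge\cA(x)$. By \eqref{eqn energy}, $u$ has zero energy. Hence $u(\tau,t)=x(t)$ and $y=x$.

This constant solution exists, because the homotopy is constant near $x$. Its linearized operator has index zero. The energy identity for the linearized equation shows that the kernel is trivial, so the solution is regular. Thus $\pm\Phi(x)$ is an $x$-chain, and Lemma \ref{lem algebra}(2) applies.
\end{proof}

We write $|B|$ for the outer Lebesgue measure of a set $B\subset I$.

\begin{lem}\label{lem measure}
Let $B$ be a set of non-degenerate parameters. Let $g$ be a non-decreasing function on $B$ with values in an interval of length $C$. Suppose that, for each $s\in B$, the value $g(s)$ is the action of a generator of $G_s$ with speed at least $v_0>0$. Then $|B|\le C/v_0$.
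\end{lem}
\begin{proof}
Extend $g$ to a non-decreasing function on $I$ with values in the closure of the same interval. Almost every $s\in B$ is a point of differentiability of $g$ and a limit of other points $s_i\in B$. After passing to a subsequence, the generators which realize $g(s_i)$ lie on one smooth branch through a generator $y$ of $G_s$. By \eqref{eqn speed}, $g'(s)=v(y)\ge v_0$. Hence $v_0|B|\le\int_Ig'\le C$.
\end{proof}

\begin{prop}\label{prop pinning}
Let $x\in\cS$ have action $a$. Let $C,v_0>0$ and $B\subset I$. Suppose that, for $s\in B$, every moving generator with action in $[a-C,a+C]$ has speed at least $v_0$. Call $s\in B$ {\bf regular} if $G_s$ is non-degenerate and no moving generator in this window has the action of a stationary generator.

Then almost every $s\in B$ is regular. Moreover, let $B'$ be the set of regular $s$ for which the bar of $x$ has length at most $C$ and its other endpoint is the action of a moving generator. Then
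\[|B'|\le 2C/v_0.\]
\end{prop}
\begin{proof}
By \eqref{eqn speed}, a moving branch of positive speed takes a given value only at isolated parameters. Thus only countably many non-degenerate $s\in B$ fail to be regular.

For regular $s$, the bar of $x$ is defined by Lemma \ref{lem algebra}(1). Split $B'$ according to whether the other endpoint is $e_s(x)$ or $d_s(x)$. Apply Lemmas \ref{lem monotone} and \ref{lem measure} to each part.
\end{proof}

\section{The connecting lemma}

\subsection{Setting and statements}
Let $x\subset Y$ be a simple hyperbolic closed orbit of a system.

\begin{definition}
A smooth function $F:Y\to[0,\infty)$ is {\bf adapted} to $x$ if it vanishes on a neighborhood of $x$, and $x$ is the only complete orbit contained in $F^{-1}(0)$.
\end{definition}

Such functions exist, because a hyperbolic closed orbit is an isolated invariant set. In (R) we deform $\alpha$ to $\alpha_s:=e^{sF}\alpha$. In (H) we deform $H$ to $H-sF$. Let $X_s$ denote the resulting vector field on $Y$. Since $dF=0$ on $F^{-1}(0)$, we have $X_s=X_0$ on this set.

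\begin{thm}\label{thm connecting Reeb}
Let $\SH(W)=0$. Let $x$ be a simple hyperbolic closed Reeb orbit of period $T$, let $F$ be adapted to $x$, and let $s_0>0$. Assume one of the following:
\begin{enumerate}[(i)]
\item $T>c(\alpha_{s_0})$;
\item $W\subset\R^{2n}$ is star-shaped and $|\mu(x)|\ge3$.
\end{enumerate}
Then $X_s$ has an orbit homoclinic to $x$ for almost every $s\in[0,s_0]$.
\end{thm}

\begin{thm}\label{thm connecting Ham}
Consider the setting {\rm(H)}, and let $b=\dim H_*(M;\K)$.
\begin{enumerate}
\item Let $M=\C P^n$, and let $F$ be adapted to a simple hyperbolic closed orbit $x$. Then $X_s$ has an orbit homoclinic to $x$ for almost every $s\in\R$.
\item Let $x_0,\dots,x_b$ be distinct simple hyperbolic closed orbits, with adapted functions $F_0,\dots,F_b$. Then, for some $i$ and some $s\in[-1,1]$, the system defined by $H-sF_i$ has an orbit homoclinic to $x_i$.
\end{enumerate}
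\end{thm}

\subsection{Sketch of the proof}
Suppose that there are no homoclinic orbits for the parameters in a compact set $B$. Lemma \ref{lem limit} shows that $\int_yF$ is then large for every long closed orbit $y$ which is not an iterate of $x$. In the Floer complex which contains $x^k$, all moving generators with action close to that of $x^k$ are therefore fast.

On the other hand, the bar of $x^k$ is short by Theorem \ref{thm bounded bars}. If its other endpoint is moving, Proposition \ref{prop pinning} forces $B$ to have small measure. What remains is to rule out a stationary other endpoint and, in (H), to deal with infinite bars.

\subsection{From closed orbits to homoclinic orbits}

\begin{lem}\label{lem limit}
Let $F$ be adapted to $x$, let $I$ be a compact interval, and let $v_0>0$. There is a closed set $P(v_0)\subset I$ with the following properties.
\begin{enumerate}
\item For $s\in P(v_0)$, the field $X_s$ has an orbit homoclinic to $x$.
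\item For each compact set $B\subset I\setminus P(v_0)$, there is a number $t_0$ as follows. If $s\in B$ and $y$ is a closed orbit of $X_s$ of period $t\ge t_0$ which is not an iterate of $x$, then
\[\int_0^tF(y(t'))\,dt'>v_0.\]
\end{enumerate}
\end{lem}
\begin{proof}
We first claim that there is $\kappa>0$ such that, for all $s\in I$, every orbit of $X_s$ other than $x$ meets $\{F\ge\kappa\}$. Let $U\subset F^{-1}(0)$ be an open neighborhood of $x$. Every orbit other than $x$ has a point outside $U$. If the claim failed, we could find orbits $z_i$ of $X_{s_i}$ with $z_i(0)\notin U$ and $\sup F\circ z_i\to0$. A subsequence would converge to a complete orbit in $F^{-1}(0)$ different from $x$. This is impossible, as $F$ is adapted.

Let $P(v_0)$ be the set of $s\in I$ for which $X_s$ has an orbit $z$ with
\begin{equation}\label{eqn homoclinic}
F(z(0))\ge\kappa,\qquad\int_\R F(z(t))\,dt\le v_0.
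\end{equation}
It is closed by Fatou's lemma. For such an orbit, $F\circ z$ is integrable and uniformly continuous, so it tends to $0$ in both directions. Both limit sets of $z$ are then invariant subsets of $F^{-1}(0)$, and hence equal $x$. This proves (1).

If (2) failed, there would be closed orbits $y_i$ of $X_{s_i}$, with $s_i\in B$, whose periods tend to infinity and along which the integral of $F$ is at most $v_0$. Parametrize them so that $F(y_i(0))\ge\kappa$. A subsequence converges on compact intervals to an orbit satisfying \eqref{eqn homoclinic}, for some $s\in B$. This contradicts the choice of $B$.
\end{proof}

\subsection{The proof of Theorem \ref{thm connecting Reeb}}
Let $I=[0,s_0]$. Fix $C>c(\alpha_{s_0})$, and in case (i) take also $C<T$. Fix $r_0>1$ with $r_0\,c(\alpha_{s_0})<C$. Let $v_0>0$, and let $B\subset I\setminus P(v_0)$ be compact. We will prove
\begin{equation}\label{eqn goal}
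|B|\le 2C/v_0.
\end{equation}
Since $P(v_0)$ is closed, this gives $|I\setminus P(v_0)|\le2C/v_0$. The theorem then follows from Lemma \ref{lem limit}(1) by letting $v_0\to\infty$.

\medskip
\noindent{\em Step 1. The Hamiltonians.}
Let $t_0>0$ be as in Lemma \ref{lem limit}(2). Fix $k$ with $kT>t_0+C+1$. Fix a slope $\sigma>kT+2C+2$ which is not a period of $\alpha$.

Choose a smooth convex function $h$ with $h=0$ on $(-\infty,1]$, $h''>0$ on $(1,r_0)$, and $h'=\sigma$ on $[r_0,\infty)$. Define $\fa:[0,\sigma]\to\R$ by
\[\fa(h'(\rho))=\rho h'(\rho)-h(\rho).\]
Then $\fa(0)=0$ and $1\le\fa'\le r_0$.

The radial coordinate of $\alpha_s$ is $r_s=re^{-sF}$. Choose a non-decreasing function $\chi(r)$ which vanishes on $\{r_{s_0}\le r_0+2\}$ and equals $1$ for large $r$. Set
\[H_s:=h(\rho_s),\qquad\rho_s:=r\big((1-\chi(r))e^{-sF}+\chi(r)\big).\]
This family is non-increasing in $s$, and it equals $h(r)$ outside a compact set.

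The $1$-periodic orbits of $H_s$ are of three kinds.
\begin{itemize}
\item The constant orbits in $\{\rho_s\le1\}$ have action $0$.
\item The orbits in $\{1<\rho_s<r_0\}$ form circles, one for each closed Reeb orbit $y$ of $\alpha_s$ of period $t<\sigma$. Their action is $\fa(t)$, and their speed is $r_s\int_yF\ge\int_yF$.
\item The orbits in $\{\rho_s\ge r_0\}$ have action at least $\fa(\sigma)$. Indeed, on this region $r\partial_rH_s-H_s=\sigma(r\partial_r\rho_s-\rho_s)+\fa(\sigma)\ge\fa(\sigma)$.
\end{itemize}

Below the level $\fa(\sigma)$, the filtered Floer homology of $H_s$ agrees with that of $h(r_s)$. This is because the two Hamiltonians coincide on $\{r_s\le r_0+2\}$, and cylinders between the relevant orbits do not cross $\{r_s=r_0+1\}$ by the integrated maximum principle \cite[Lemma 7.2]{AS}. Hence
\[\HF^{<\fa(t)}(H_s)\cong\SH^{<t}(\alpha_s)\quad\text{for }t<\sigma,\]
compatibly with the persistence maps. For this identification see \cite[Section 4.1]{FLS} and, for degenerate forms, \cite[Section 3]{CGGM}. By Theorem \ref{thm bounded bars}(1), no bar of $H_s$ contains a subinterval of $(0,\fa(\sigma))$ longer than $r_0c(\alpha_{s_0})$.

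\medskip
\noindent{\em Step 2. The stationary generators.}
The circles which correspond to the iterates $x^j$ lie where $F=0$, so they do not depend on $s$. We add a small time-dependent Hamiltonian supported near them, as in \cite[Proposition 2.2]{CFHW}. Each circle splits into two non-degenerate orbits $\check x^j$ and $\hat x^j$, with $\cA(\check x^j)<\cA(\hat x^j)$. The number of local Floer cylinders between them is even. In case (ii), their degrees are $j\mu(x)$ and $j\mu(x)+1$, up to a common shift.

We then add a much smaller Hamiltonian given by Lemma \ref{lem K}. Let $K$ be the total perturbation, and let $G_s:=H_s+K$. We are now in the setting of Section \ref{subsection setting}, with $\cS=\{\check x^j,\hat x^j\}$. Let $a$ be the action of $\check x^k$. It is close to $\fa(kT)$. If $K$ is small enough, then the following hold.
\begin{enumerate}
\item[(A)] For $s\in B$, every moving generator with action in $[a-C,a+C]$ has speed at least $v_0$.
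\item[(B)] For regular $s$, the bar of $\check x^k$ has length at most $C$.
\item[(C)] For almost complex structures close to a fixed one, every Floer cylinder asymptotic to $\check x^k$ with energy at most $\cA(\hat x^k)-\cA(\check x^k)$ stays in a fixed isolating neighborhood of the circle of $x^k$.
\end{enumerate}

To see (A), let $K\to0$. The moving generators in the window then accumulate on orbits of $H_s$, with $s\in B$, which come from closed Reeb orbits of period at least $t_0$. These are not iterates of $x$. So their speed exceeds $v_0$ by Lemma \ref{lem limit}(2).

Statement (B) follows from Step 1 and the stability of barcodes.

For (C), note that the energy bound tends to zero with $K$. If (C) failed, Gromov--Floer compactness would give a $1$-periodic orbit of some $H_s$ touching the boundary of the isolating neighborhood.

\medskip
\noindent{\em Step 3. The other endpoint is moving.}
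Let $s\in B$ be regular. Suppose that the other endpoint of the bar of $\check x^k$ is the action of a stationary generator $w$. By regularity, $w$ is the only generator with that action.

Suppose that $w=\hat x^k$. Then some $\hat x^k$-chain $z$ has a boundary in which $\check x^k$ occurs. By (C), the only cylinders from generators of $z$ to $\check x^k$ are the local cylinders from $\hat x^k$. Their number is even, which is a contradiction.

Thus $w$ is $\check x^j$ or $\hat x^j$ with $j\ne k$. In case (i), $|\fa(jT)-\fa(kT)|\ge T>C$, which contradicts (B) for small $K$. In case (ii), the degrees of $w$ and $\check x^k$ differ by $(j-k)\mu(x)$ or by $(j-k)\mu(x)+1$. Both have absolute value at least $2$, which contradicts Lemma \ref{lem algebra}(1).

So every regular $s\in B$ lies in the set $B'$ of Proposition \ref{prop pinning}. This proves \eqref{eqn goal}. \qed

\subsection{The proof of Theorem \ref{thm connecting Ham}}
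Let $C=C(M,\omega)$ be as in Theorem \ref{thm bounded bars}(2). Given $x$, $F$ and a multiple $k$ of the period of $x$, we set
\[G_s(t,z):=k(H-sF)(kt,z)+K(t,z).\]
Here $K$ is a small perturbation independent of $s$. We first choose it so that $G_0$ is non-degenerate and its generators have distinct actions. We then adjust it much more slightly by Lemma \ref{lem K}.

The points of $x$ over $t=0$ are non-degenerate fixed points of $\phi_H^k$. Let $\cS$ consist of the corresponding orbits of $G_s$, with all their cappings. The degrees of these generators are congruent modulo $2N$. In particular they have the same parity. By Lemma \ref{lem algebra}(1), we obtain:
\begin{enumerate}
\item[($\star$)] If the bar of a stationary generator is finite, then its other endpoint is the action of a moving generator.
\end{enumerate}

Let $B\subset I\setminus P(v_0)$ be compact, and let $k\ge t_0$. As in (A) above, for small $K$ every moving generator has speed at least $v_0$ when $s\in B$. Fix $\bar x\in\cS$, of action $a$ and degree $i$. By ($\star$) and Proposition \ref{prop pinning},
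\begin{equation}\label{eqn finite}
\big|\{s\in B\text{ regular}\mid\text{the bar of $\bar x$ is finite}\}\big|\le2C/v_0.
\end{equation}

(1) Let $I$ be any compact interval. Suppose that the bar of $\bar x$ is infinite at a regular parameter $s$. Then $a=c_i(G_s)$. By Theorem \ref{thm bounded bars}(3), the number $g(s):=c_{i-2}(G_s)$ lies in $[a-A,a]$ and is non-decreasing in $s$. It is the action of a generator of degree $i-2$. This generator is moving, because $2N=2n+2\ge4$.

By Lemma \ref{lem measure}, such parameters form a set of measure at most $A/v_0$. Together with \eqref{eqn finite}, this gives $|B|\le(2C+A)/v_0$. We conclude as in the proof of Theorem \ref{thm connecting Reeb}.

(2) Suppose that there are no such homoclinic orbits. Then we can take $B=I=[-1,1]$ for each of the $b+1$ families. Fix $v_0>2C$, a large common multiple $k$ of the periods, and one perturbation $K$ for all the families. The families then share the Hamiltonian $G_0$.

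Up to recapping, $G_0$ has exactly $b$ infinite bars. Hence, for some $i$, a stationary generator $\bar x$ coming from $x_i$ has a finite bar at $s=0$. Consider the family defined by $F_i$, and apply Lemma \ref{lem monotone}.

If $e_0(\bar x)>-\infty$, then $e_s(\bar x)>-\infty$ for all non-degenerate $s>0$. Otherwise $d_0(\bar x)<\infty$, and then $d_s(\bar x)<\infty$ for all non-degenerate $s<0$. In both cases the left side of \eqref{eqn finite} is at least $1$. This contradicts $v_0>2C$. \qed

\section{Hyperbolic orbits of large period or large index}

The connecting lemma needs a suitable hyperbolic orbit. We find one near any non-hyperbolic orbit, and then treat the case in which every closed orbit is hyperbolic.

\subsection{Near a non-hyperbolic orbit}
The following lemma is a variant of the classical Birkhoff--Lewis argument; compare \cite{Zehnder,Contreras}.

\begin{lem}\label{lem elliptic}
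Suppose that a bumpy system has a non-hyperbolic closed orbit. Then an arbitrarily small perturbation has any prescribed number of simple hyperbolic closed orbits, with periods as large as we wish.
\end{lem}
\begin{proof}
Let $P$ be the return map of the underlying simple orbit, with fixed point $0$, and let $L=DP(0)$. Split the tangent space as $E\oplus E'$, where $L|_{E'}$ is hyperbolic and $L|_E$ is a sum of rotations by angles $\theta_1,\dots,\theta_l$. Here $l\ge1$. After an insertion, we may assume that $\theta_1,\dots,\theta_l,2\pi$ are rationally independent.

Fix a large integer $R$. By the Birkhoff normal form theorem, in suitable symplectic coordinates
\[P=L\circ\phi_S^1+O(|z|^R),\]
where $S$ is an $L$-invariant polynomial vanishing to third order. By invariance, $S$ has no terms which are linear in the $E'$-variables. Also, $S|_E$ is a polynomial in the action variables $J_1,\dots,J_l$ of $E$.

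By a small insertion which adds $\epsilon\sum J_i^2$ to $S$, we make the Hessian $\partial_J^2S(0)$ invertible. Next, we cut off a generating function of the remainder on a ball of radius $\delta$. This insertion tends to the identity in $C^{R-1}$ as $\delta\to0$. So we may assume that $P=L\circ\phi_S^1$ near $0$.

Now $E$ is invariant. In action-angle coordinates on $E$,
\[P(J,\vartheta)=(J,\vartheta+\theta+\partial_JS(J)).\]
The frequency map is a local diffeomorphism. Hence there are invariant tori, arbitrarily close to $0$, which consist of periodic points of arbitrarily large minimal period $q$.

At such a point $z$, the map $DP^q(z)$ preserves $E$ and $E'$. It is hyperbolic on $E'$ when $z$ is close to $0$. On $E$ it is a shear $(J,\vartheta)\mapsto(J,\vartheta+q\,\partial_J^2S\cdot J)$.

Insert a map which fixes $z$ and is supported away from the rest of its orbit. We choose its derivative at $z$ to be the identity on $E'$, and $(J,\vartheta)\mapsto((1+\epsilon)^{-1}J,(1+\epsilon)\vartheta)$ on $E$. The new return map is block triangular on $E$, with eigenvalues $(1+\epsilon)^{\pm1}$. So the orbit of $z$ becomes hyperbolic. The same can be done on several tori at once.
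\end{proof}

\subsection{When all closed characteristics are hyperbolic}
The following proposition adapts to star-shaped hypersurfaces the use of torsion in Hingston's equivariant Morse theory \cite{Hingston}.

\begin{prop}\label{prop Hingston}
Let $Y\subset\R^{2n}$ be a star-shaped hypersurface with $n\ge2$, and suppose that all its closed Reeb orbits are hyperbolic. Then, for every odd prime $p$, there is a simple closed orbit whose index is a positive multiple of $p$.
\end{prop}
\begin{proof}
Set $m:=(n-1)p$, and suppose that there is no such orbit. By \eqref{eqn homogeneous},
\begin{equation}\label{eqn barrier}
\text{if $x$ is simple and $\mu(x^j)=m$, then $p$ divides $j$.}
\end{equation}
We will contradict this in a finite dimensional model.

\medskip
\noindent{\em Step 1. The model.}
Let $r$ be the function on $\C^n$ which is homogeneous of degree two and equals $1$ on $Y$. Choose constants $a_1,a_2>0$ with $a_1|z|^2\le r\le a_2|z|^2$. Let $\rho$ be a smooth function which equals $a_1|z|^2$ near $0$, equals $r$ on $\{1/2\le r\le3\}$, and equals $a_2|z|^2$ outside a compact set. We require that $\rho/r$ be non-decreasing along rays.

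Let $H=h(\rho)$. Here $h$ is smooth and convex, $h(t)=\delta t$ for $t\le1$, $h''>0$ on $(1,2)$, and $h'=\sigma$ on $[2,\infty)$. We take $\delta>0$ so small that $0$ is the only $1$-periodic orbit in $\{r\le1\}$, and $\delta a_1<\pi$. We take $\sigma>\sigma_0:=\pi(m+1)/a_1$ with $\sigma a_2\notin\pi\Z$.

Define $\fa$ as before. The orbits in $\{1<r<2\}$ correspond to the closed Reeb orbits of period $t<\sigma$, and have action $\fa(t)>0$. The orbits in $\{r\ge2\}$ have action at least $\fa(\sigma)$. By convexity,
\begin{equation}\label{eqn lower}
H\ge\delta a_1|z|^2,\qquad H\ge\pi(m+1)|z|^2-\fa(\sigma_0).
\end{equation}

For a loop $z=\sum z_je^{2\pi ijt}$, the action is $\pi\sum j|z_j|^2-\int_0^1 H(z)\,dt$. Since the Hessian of $H$ is bounded, we can apply the saddle point reduction \cite{AZ,CZ}. For a large integer $Q\ge m$, we maximize over the modes $j<-Q$ and minimize over the modes $j>Q$. This gives a smooth, $S^1$-invariant function $\Psi$ on the span of the modes $|j|\le Q$. It satisfies the Palais--Smale condition, and its critical points are the $1$-periodic orbits of $H$.

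Put $\nu:=2nQ+n$. Let $V_l$ be the span of the modes $-Q\le j\le l$. The origin is a non-degenerate critical point. Its negative space is $V_0$, which has dimension $n+\nu$.

A closed Reeb orbit $x^j$, with $x$ simple, gives a non-degenerate critical circle with stabilizer $\Z_j$. Its negative space $E^-$ is a $\Z_j$-representation of dimension $\mu(x^j)+\nu$; see \cite{CZ,Viterbo}. For $d$ dividing $j$, the $\Z_d$-fixed loops form the same model for $H/d$, with cut-off $\lfloor Q/d\rfloor$. So \eqref{eqn homogeneous} gives
\begin{equation}\label{eqn fixed}
\dim(E^-)^{\Z_d}=\mu(x^j)/d+2n\lfloor Q/d\rfloor+n.
\end{equation}

Choose a regular value $c\in(\fa(\sigma_0),\fa(\sigma))$, and let
\[X:=\{\Psi\le c\}/\{\Psi\le-1\}.\]
By equivariant Morse theory \cite{Wasserman}, $X$ is obtained from the representation sphere $S:=S^{V_0}$ by attaching finitely many cells $S^1\times_{\Z_j}D(E^-)$, up to equivariant homotopy equivalence. We call $\mu(x^j)$ the \emph{index} of such a cell.

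By \eqref{eqn lower}, we have $\Psi\le-\delta a_1\|z\|_{L^2}^2$ on $V_0$, and $\Psi\le\fa(\sigma_0)-\pi\|z\|_{L^2}^2$ on $V_m$. Hence
\begin{equation}\label{eqn extension}
\text{the inclusion $S\to X$ extends to an equivariant map $S^{V_m}\to X$.}
\end{equation}

\medskip
\noindent{\em Step 2. Ordering the cells by index.}
Let $Z'$ be obtained from $Z$ by attaching a cell with stabilizer $\Z_{j'}$ and negative space $E'$. Suppose that the next cell has stabilizer $\Z_j$, negative space $E$, and no larger index. Its attaching map is determined by a $\Z_j$-map from the unit sphere $S(E)$ to $Z'$.

Let $d$ divide $j$. If $d$ does not divide $j'$, then $Z'^{\Z_d}=Z^{\Z_d}$. Otherwise, the pair $(Z'^{\Z_d},Z^{\Z_d})$ is $(\dim E'^{\Z_d}-1)$-connected, and $\dim S(E)^{\Z_d}\le\dim E'^{\Z_d}-1$ by \eqref{eqn fixed}. By induction over the equivariant cells of $S(E)$, the attaching map can be equivariantly deformed into $Z$.

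We may therefore assume that the cells are attached in order of increasing index, and that cells of equal index are attached simultaneously. Let $X_i$ be the union of $S$ and the cells of index at most $i$.

From now on, cohomology is reduced and has coefficients in $\Z_p$. Let $u$ generate $H^2(BS^1)$. Then $H^*_{S^1}(S)$ is a free $\Z_p[u]$-module on one generator of degree $n+\nu$.

\medskip
\noindent{\em Step 3. The map $H^i_{S^1}(X_m)\to H^i_{S^1}(S)$ is onto for all large $i$.}
The fixed sphere $S^{\Z_p}$ has dimension $2n\lfloor Q/p\rfloor+2n$. By \eqref{eqn fixed}, the remaining cells of $X_m^{\Z_p}$ have dimension at most
\[m/p+2n\lfloor Q/p\rfloor+n+1=\dim S^{\Z_p}.\]
So $H^*(X_m^{\Z_p})\to H^*(S^{\Z_p})$ is onto. The same holds in $\Z_p$-equivariant cohomology, since $\Z_p$ acts trivially on these two spaces.

In large degrees, restriction to the fixed set is an isomorphism on $H^*_{\Z_p}$, because the action on the complement is free. Hence $H^i_{\Z_p}(X_m)\to H^i_{\Z_p}(S)$ is onto for large $i$.

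Finally, integration along the circle fibers gives natural maps $H^{i+1}_{\Z_p}\to H^i_{S^1}$. They are onto by the Gysin sequence, since the Euler class $pu$ vanishes. This proves the claim.

\medskip
\noindent{\em Step 4. The contradiction.}
Let $q:=m-1+\nu$. The number $q-(n+\nu)=(n-1)p-(n+1)$ is even and nonnegative. So there is a nonzero class $\tau\in H^q_{S^1}(S)$. By Step 3, for large $i$ the class $u^i\tau$ extends to a class $\xi\in H^{q+2i}_{S^1}(X_m)$.

The space $X_{m-1}$ has dimension at most $q+1$. By the Gysin sequence, multiplication by $u^i$ maps $H^q_{S^1}(X_{m-1})$ onto $H^{q+2i}_{S^1}(X_{m-1})$. Write $\xi|_{X_{m-1}}=u^i\eta$. Then $\eta|_S=\tau$.

The obstruction to extending $\eta$ to $X_m$ is a class $o\in H^{q+1}_{S^1}(X_m,X_{m-1})$. Since $u^i\eta$ extends, we have $u^io=0$. Now $H^*_{S^1}(X_m,X_{m-1})$ is a direct sum over the cells of index $m$. Each summand is a shift of the cohomology of $B\Z_j$, twisted by the orientation character of $E^-$. By \eqref{eqn barrier}, $p$ divides $j$. So each summand is either zero or a shift of $H^*(B\Z_p)$, and $u$ acts injectively on it. Thus $o=0$, and $\eta$ extends to $X_m$.

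The cells of index greater than $m$ have relative cohomology only in degrees at least $q+2$. Hence $\tau$ extends to all of $X$. By \eqref{eqn extension}, it then extends to $S^{V_m}$. But $H^q_{S^1}(S^{V_m})=0$, because $\dim V_m=n+\nu+2nm>q$. This is the desired contradiction.
\end{proof}

\section{Generic homoclinic orbits and positivity of entropy}

We will use the following form of the Baire argument. A hyperbolic closed orbit continues uniquely to all nearby systems. The space of pairs consisting of a system and a finite list of hyperbolic closed orbits is second countable. So it is covered by countably many open sets of systems, each with a continued list of orbits. If a property of such pairs is open and dense on each of these sets, then it holds for all lists of a generic system.

\subsection{The proof of Theorem \ref{thm Reeb generic}}
The conditions $T>c(\alpha)$ and $|\mu(x)|\ge3$ are open conditions on the pair $(\alpha,x)$. Under either of them, Theorem \ref{thm connecting Reeb} applies for all small $s_0$. Together with Lemma \ref{lem transverse}, it gives an arbitrarily small perturbation for which $x$ has a transverse homoclinic orbit. This property is open, so the Baire argument proves (1) and (2). On a convex hypersurface, every hyperbolic closed orbit has $\mu\ge n+1\ge3$; see \cite{HWZ,LZ}.

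For (3), let $\mathcal P$ be the open set of forms with a transverse homoclinic orbit. A generic form is bumpy, satisfies (1), and does not lie on the boundary of $\mathcal P$. Let $\alpha$ be such a form, and suppose that $\alpha\notin\mathcal P$. Then $\alpha\notin\overline{\mathcal P}$.

Suppose that $\alpha$ has a non-hyperbolic closed orbit. By Lemma \ref{lem elliptic}, there are forms $\alpha'$ arbitrarily close to $\alpha$ with a simple hyperbolic orbit of period greater than $2c(\alpha)>c(\alpha')$. By the first paragraph, $\alpha'\in\overline{\mathcal P}$. Hence $\alpha\in\overline{\mathcal P}$, which is a contradiction.

So all closed orbits of $\alpha$ are hyperbolic. By (1), the simple ones have period at most $c(\alpha)$. By non-degeneracy, there are finitely many of them. \qed

\subsection{The proof of Theorem \ref{thm sphere}}
The symplectic homology of a star-shaped domain vanishes, so Theorem \ref{thm Reeb generic} applies. Let $\alpha$ be generic, and suppose that $\alpha\notin\mathcal P$. By part (3), all its closed orbits are hyperbolic. Proposition \ref{prop Hingston} with $p=3$ gives a simple closed orbit with $\mu\ge3$. By part (2), this orbit has a transverse homoclinic orbit, which is a contradiction. Hence the open set $\mathcal P$ is dense.

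Each $\alpha\in\mathcal P$ has a compact hyperbolic set $\Lambda$ with positive entropy and exponentially many closed orbits. We have
\[h_{top}(\Lambda)\le\hbar^{\SH}(\alpha)\le h_{top}(\alpha).\]
The first inequality is \cite[Theorem B]{CGGM}. The second is \cite[Theorem 1.2]{FLS}, stated for arbitrary contact forms as \cite[Theorem A]{CGGM}. \qed

\subsection{The proof of Theorem \ref{thm Ham generic}}
(1) The adapted functions in Theorem \ref{thm connecting Ham} can be taken arbitrarily small. By that theorem and Lemma \ref{lem transverse}, among any $b+1$ hyperbolic periodic orbits, at least one has a transverse homoclinic point after an arbitrarily small perturbation. On $\C P^n$ this holds for each single orbit. The Baire argument proves (1).

(2) By (1), it suffices to approximate a bumpy $\phi$ by diffeomorphisms with at least $b+1$ hyperbolic periodic orbits. If $\phi$ has a non-hyperbolic periodic orbit, we use Lemma \ref{lem elliptic}.

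Otherwise, we claim that $\phi$ itself has infinitely many periodic orbits. If not, let $k$ be $2N$ times a common multiple of their periods. By \eqref{eqn homogeneous}, every generator of the Floer complex of $\phi^k$ has degree divisible by $2N$. But the Floer homology is nonzero in degrees $n$ and $n-2$. This is impossible if $N\ge2$ or if $n$ is odd.

Finally, the barcode entropy of $\phi$ is at least the entropy of any compact hyperbolic set \cite[Theorem B]{CGG}. So it is positive whenever there is a transverse homoclinic point. \qed

\begin{thebibliography}{99}

\bibitem{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem{ABW} P. Albers, B. Bramham and C. Wendl, \emph{On nonseparating contact hypersurfaces in symplectic $4$-manifolds}, Algebr. Geom. Topol. 10 (2010).

\bibitem{AM} M. Alves and M. Meiwes, \emph{Dynamically exotic contact spheres in dimensions $\ge7$}, Comment. Math. Helv. 94 (2019).

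\bibitem{AZ} H. Amann and E. Zehnder, \emph{Periodic solutions of asymptotically linear Hamiltonian systems}, Manuscripta Math. 32 (1980).

\bibitem{BK} G. Benedetti and J. Kang, \emph{Relative Hofer--Zehnder capacity and positive symplectic homology}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{CFHW} K. Cieliebak, A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology II: Stability of the action spectrum}, Math. Z. 223 (1996).

\bibitem{CGG} E. \c{C}ineli, V. Ginzburg and B. G\"urel, \emph{Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective}, arXiv:2111.03983.

\bibitem{CGGM2} E. \c{C}ineli, V. Ginzburg, B. G\"urel and M. Mazzucchelli, \emph{Invariant sets and hyperbolic closed Reeb orbits}, arXiv:2309.04576.

\bibitem{CGGM} E. \c{C}ineli, V. Ginzburg, B. G\"urel and M. Mazzucchelli, \emph{On the barcode entropy of Reeb flows}, arXiv:2401.01421.

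\bibitem{Survey} E. \c{C}ineli, V. Ginzburg, B. G\"urel and M. Mazzucchelli, \emph{Topics in symplectic dynamics: barcode entropy}, arXiv:2605.25965.

\bibitem{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman, \emph{Generic properties of $3$-dimensional Reeb flows: Birkhoff sections and entropy}, Comment. Math. Helv. 99 (2024).

\bibitem{CZ} C. Conley and E. Zehnder, \emph{Morse-type index theory for flows and periodic solutions for Hamiltonian equations}, Comm. Pure Appl. Math. 37 (1984).

\bibitem{Contreras} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. 172 (2010).

\bibitem{EP} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

\bibitem{FLS} E. Fender, S. Lee and B. Sohn, \emph{Barcode entropy for Reeb flows on contact manifolds with Liouville fillings}, arXiv:2305.04770.

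\bibitem{GG} V. Ginzburg and B. G\"urel, \emph{Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms}, Duke Math. J. 163 (2014).

\bibitem{GS} V. Ginzburg and J. Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. 29 (2018).

\bibitem{Hingston} N. Hingston, \emph{Equivariant Morse theory and closed geodesics}, J. Differential Geom. 19 (1984).

\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998).

\bibitem{Irie15} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015).

\bibitem{Irie21} K. Irie, \emph{Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows}, J. Symplectic Geom. 19 (2021).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

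\bibitem{LS} P. Le Calvez and M. Sambarino, \emph{Homoclinic orbits for area preserving diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{LZ} Y. Long and C. Zhu, \emph{Closed characteristics on compact convex hypersurfaces in $\R^{2n}$}, Ann. of Math. 155 (2002).

\bibitem{MS} L. Macarini and F. Schlenk, \emph{Positive topological entropy of Reeb flows on spherizations}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

\bibitem{Oliveira} F. Oliveira, \emph{On the generic existence of homoclinic points}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{Pixton} D. Pixton, \emph{Planar homoclinic points}, J. Differential Equations 44 (1982).

\bibitem{Rabinowitz} P. Rabinowitz, \emph{Homoclinic orbits for a class of Hamiltonian systems}, Proc. Roy. Soc. Edinburgh Sect. A 114 (1990).

\bibitem{Robinson} R. C. Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. 92 (1970).

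\bibitem{Shelukhin} E. Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. 195 (2022).

\bibitem{Struwe} M. Struwe, \emph{Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. 20 (1990).

\bibitem{Takens} F. Takens, \emph{Homoclinic points in conservative systems}, Invent. Math. 18 (1972).

\bibitem{UZ} M. Usher and J. Zhang, \emph{Persistent homology and Floer--Novikov theory}, Geom. Topol. 20 (2016).

\bibitem{Viterbo} C. Viterbo, \emph{Equivariant Morse theory for starshaped Hamiltonian systems}, Trans. Amer. Math. Soc. 311 (1989).

\bibitem{Wasserman} A. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969).

\bibitem{Xia} Z. Xia, \emph{Homoclinic points in symplectic and volume-preserving diffeomorphisms}, Comm. Math. Phys. 177 (1996).

\bibitem{Zehnder} E. Zehnder, \emph{Homoclinic points near elliptic fixed points}, Comm. Pure Appl. Math. 26 (1973).

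\end{thebibliography}

\end{document}
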